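\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bbD}{\mathbb D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\fh}{\mathfrak h}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Orthogonality catastrophe and spectral shift]{The orthogonality catastrophe and the spectral shift function}
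\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1967 Anderson predicted that the overlap of the ground states of a Fermi gas with and without an impurity decays like a power of the size of the system, the exponent being a sum of squared phase shifts. Nozi\`eres and De Dominicis found the same exponent in the Fermi edge singularity. Rigorous work has produced upper bounds, with an exponent that sees the phase shifts only modulo $\pi$, and the exact exponent for a point interaction. We determine the edge exponent for every bounded, compactly supported potential on $\R^d$, with no assumption on its sign, size or symmetry. At all but countably many Fermi energies it is a sum of squared eigenphases of the scattering matrix, taken on branches that add up to the spectral shift function. At all but countably many energies we also prove Anderson's formula for the overlap in a ball, for every radial potential of this class. The branches are determined by the zero modes of a non-Fredholm suspension operator.
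\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and background}

Let $H_0=-\Delta$ and $H=H_0+V$ act in $L^2(\R^d)$, where $V$ is real, bounded and compactly supported. Confine non-interacting fermions to a container of size $L$, and fill all states of $H_0$ below a Fermi energy $E>0$. Anderson \cite{An1} observed that the resulting state is almost orthogonal to the ground state of the perturbed gas. For a radial potential in a ball he then argued \cite{An2} that the squared overlap behaves like $L^{-\alpha}$, where
\begin{equation}\label{anderson}
\alpha=\frac1{\pi^2}\sum_{\ell\ge0}d_\ell\,\delta_\ell(E)^2 .
\end{equation}
Here $d_\ell$ is the dimension of the space of spherical harmonics of degree $\ell$. The phase shift $\delta_\ell$ is not reduced modulo $\pi$: it is fixed by continuity along $sV$, $0\le s\le1$, starting from zero.

Nozi\`eres and De Dominicis \cite{ND} found that \eqref{anderson} also governs the distribution of the energy given to the infinite gas when $V$ is switched on suddenly. This is the Fermi edge singularity. For potentials without symmetry the expected exponent is $-(2\pi)^{-2}\tr(\log S(E))^2$, where $S(E)$ is the scattering matrix \cite{YY}. This expression requires a choice of logarithm.

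Mathematical work on the problem began with the bounds of \cite{KOS} and \cite{GKM}. The strongest general result known to us is due to Gebert, K\"uttler, M\"uller and Otte \cite{GKMO}. For $V\ge0$, almost every $E$ and suitable sequences of lengths, they bound the squared overlap from above by $L^{-\gamma+o(1)}$, where
\begin{equation}\label{gamma}
\gamma=\frac1{\pi^2}\tr\Big(\arcsin\frac{|S(E)-1|}2\Big)^2 .
\end{equation}
Frank and Pushnitski \cite{FP} obtained an upper bound with the same exponent for a related determinant in infinite volume. Gebert \cite{Ge} proved \eqref{anderson} for a point interaction, where the overlap is a Cauchy determinant. To our knowledge the exact exponent has not been established for ordinary potentials, in either form of the problem.

The difficulty is as follows. The quantities in question are determinants built from the two Fermi projections. Upper bounds follow from traces of powers, and these depend only on $\sin^2\delta_\ell$. A lower bound needs control of every small factor of the determinant. For strong potentials there are finitely many such factors, and they change the exponent.

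\subsection{An overview of the results}

Let $\Omega\ni0$ be a bounded open set, and let $H_{0,L}$ and $H_L$ be the Dirichlet restrictions of $H_0$ and $H$ to $L\Omega$. Let $\Phi_L$ be the Slater determinant of the eigenfunctions of $H_{0,L}$ with eigenvalues below $E$, and let $\mathcal E_L$ be the sum of these eigenvalues. We denote by $\sigma_L$ the spectral measure of $\mathbb H_L-\mathcal E_L$ in the state $\Phi_L$, where $\mathbb H_L$ is the many-body operator obtained from $H_L$. The spectral shift function of the pair $(H,H_0)$ is denoted by $\xi$.

\begin{theorem}\label{thmA}
Let $d\ge1$ and let $V$ be real, bounded and compactly supported. As $L\to\infty$, the measures $\sigma_L$ converge weakly to a probability measure $\sigma$ that does not depend on $\Omega$. For all $E>0$ outside a countable set, $\supp\sigma$ has a least point $w_0$, and
\[
\sigma([w_0,w_0+\eps])=\eps^{\alpha+o(1)}\quad(\eps\downarrow0),\qquad \alpha=\sum_j\kappa_j^2 .
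\]
Here $(\kappa_j)$ is the summable real sequence constructed in Section \ref{sec_det}. The numbers $e^{-2\pi i\kappa_j}$ with $\kappa_j\notin\mathbb Z$ are the eigenvalues of $S(E)$ different from $1$, with multiplicity, and
\[
\sum_j\kappa_j=\xi(E).
\]
\end{theorem}

Suppose next that $V$ is radial and that $\Omega$ is the unit ball. The number of particles in each partial wave is then conserved. Let $\Psi_L$ be the lowest state of $\mathbb H_L$ in which these numbers are the same as in $\Phi_L$. States with any other occupation numbers are orthogonal to $\Phi_L$.

\begin{theorem}[Anderson's formula]\label{thmB}
Let $d\ge2$ and let $V$ be real, bounded, radial and compactly supported. For all $E>0$ outside a countable set, the exponent of Theorem \ref{thmA} is given by \eqref{anderson}, and
\[
\lim_{L\to\infty}\frac{\log|\langle\Phi_L,\Psi_L\rangle|^2}{\log L}=-\frac1{\pi^2}\sum_{\ell\ge0}d_\ell\,\delta_\ell(E)^2 .
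\]
\end{theorem}

We make no claim about the ground state overlap in a finite container for non-radial $V$. Unlike \cite{GKMO}, we do not allow a background potential.

One step of the proof, in Section \ref{sec_index}, draws on the work of Carey, Levitina, Potapov and Sukochev \cite{CLPS} on the Witten index of a suspension $\frac d{dt}+A(t)$ whose endpoints have essential spectrum at zero. They cut off the perturbation by spectral projections of the unperturbed operator, which leads to a pair with a known trace formula. They return to the original pair by writing the trace as an integral along a path of perturbations. A large-time limit then produces the spectral shift function.

In our problem
\[
A(t)=H_0-E+\one_{(0,\infty)}(t)V,
\]
and the cut-off has to remove a neighbourhood of the Fermi level instead of the high energies. Applied to $V$, it counts the zero modes of the suspension in terms of $\xi(E)$. A separate cut-off, applied to the difference of the Fermi projections, gives the large-time behaviour of a determinant that equals the Laplace transform of $\sigma$. The outcome is that $\alpha$ is $\gamma$ plus the sum of the decay exponents of the zero modes. To turn this into a sum of squares, we differentiate the zero modes with respect to $E$. This shows that their exponents come in unbroken arithmetic progressions.

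\subsection{Summary of the exposition}

Section \ref{sec_prelim} contains the scattering theory that we need and two elementary lemmas. Section \ref{sec_D} describes the difference of the Fermi projections modulo the trace class. The zero modes are counted in Section \ref{sec_index} and analysed in Section \ref{sec_zero}. Theorem \ref{thmA} is proved in Section \ref{sec_det} and Theorem \ref{thmB} in Section \ref{sec_radial}.

\section{Preliminaries}\label{sec_prelim}

We write $\cL_p$ for the Schatten ideals and $\|\cdot\|_p$ for their norms. The notation $X\asymp Y$ means that $X/Y$ lies between two positive constants. Let $V$ vanish outside the ball $B=\{|x|<r_0\}$. Put $\cH=L^2(\R^d)$, $\cK=L^2(B)$ and $\fh=L^2(\mathbb S^{d-1})$, and let $\chi$ be the projection of $\cH$ onto $\cK$. The resolvents of $H_0$ and $H$ are $R_0(z)$ and $R(z)$.

The following facts are standard; see \cite[Chapters 1, 6 and 9]{Ya2}, and \cite[Section B.9]{Si1} for (v).

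\begin{enumerate}
\item[(i)] The map $u\mapsto u_0$, $u_0(\lambda)=2^{-1/2}\lambda^{(d-2)/4}\hat u(\sqrt\lambda\,\cdot)$, diagonalises $H_0$ on $L^2(\R_+;\fh)$. For $u\in\cK$ we write $u_0(\lambda)=\Gamma(\lambda)u$. The function $\Gamma$ is holomorphic on $\C\setminus(-\infty,0]$ with values in $\cL_2$, and $\Gamma(\lambda)^*$ is injective for $\lambda>0$.
\item[(ii)] The operator $a(z)=1+\chi R_0(z)V$ on $\cK$ is invertible for $z\notin\R$. It has holomorphic continuations $a_\pm$ from the upper and lower half-planes across $(0,\infty)$. On that half-line they are invertible, and $a_+-a_-=2\pi i\,\Gamma^*\Gamma V$.
\item[(iii)] The part of $H$ in $(0,\infty)$ is diagonalised on $L^2(\R_+;\fh)$ by a map $u\mapsto u_1$. For $u\in\cK$ one has $u_1(\lambda)=\Gamma_1(\lambda)u$, where $\Gamma_1^*=a_+^{-1}\Gamma^*$.
\item[(iv)] The scattering matrix $S=1-2\pi i\,\Gamma Va_+^{-1}\Gamma^*$ is unitary, and $\|S(\lambda)-1\|\to0$ as $\lambda\to\infty$. The function $\xi$, normalised to vanish near $-\infty$, is continuous on $(0,\infty)$. It satisfies Krein's formula $\tr(f(H)-f(H_0))=\int f'\xi$ for $f\in C_c^\infty(\R)$, and the Birman--Krein formula $\det S=e^{-2\pi i\xi}$.
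\item[(v)] The operators $\chi e^{-tH_0}$ and $\chi e^{-tH}$ are trace class for $t>0$.
\end{enumerate}
By (ii), $a_+^{-1}a_-=1-2\pi i\,a_+^{-1}\Gamma^*\Gamma V$. Hence $a_+^{-1}a_-$ and $S$ have the same spectrum away from $1$, and
\begin{equation}\label{inter}
S\,\Gamma Va_-^{-1}=\Gamma Va_+^{-1}.
\end{equation}

\begin{definition}
An energy $E>0$ is regular if $-1$ is not an eigenvalue of $S(E)$.
\end{definition}

By (iv) and the analytic Fredholm theorem, the other energies form a discrete subset of $(0,\infty)$. Around a regular energy we fix a disc $\bbD$ on which $a_\pm^{-1}$ are bounded and
\[
S(z)=e^{-2\pi i\beta(z)},\qquad \|\beta(z)\|\le b_0<\tfrac12 .
\]
Here $\beta$ is holomorphic, $\cL_1$-valued and self-adjoint for real $z$. In this notation the number \eqref{gamma} is $\tr\beta(E)^2$.

The first lemma is a form of Szeg\H o's limit theorem.

\begin{lemma}\label{szego}
Let $C$ be a convolution operator on a vector-valued $L^2(\R)$, with symbol $c\in L^1(\R;\cL_1)$ such that $\sup\|c\|<1$. Let $F$ be the indicator function of an interval of length $T$. Then, as $T\to\infty$,
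\[
\frac{\tr(FCF)^p}T\to\frac1{2\pi}\int\tr c(s)^p\,ds,\qquad
\frac{\log\det(1-FCF)}T\to\frac1{2\pi}\int\log\det(1-c(s))\,ds .
\]
\end{lemma}

\begin{proof}
We have $\|FCF\|_1\le\frac T{2\pi}\int\|c\|_1$ and $\tr FC^pF=\frac T{2\pi}\int\tr c^p$. The kernel of $C$ lies in $L^2(\R;\cL_2)$, so that $\|CF\|_2^2=O(T)$ and $\|FC(1-F)\|_2^2=o(T)$. Therefore $\|FC^pF-(FCF)^p\|_1=o(T)$, which gives the first limit. The second follows by dominated convergence in the series for the logarithm.
\end{proof}

We shall combine it with the identity
\begin{equation}\label{integral}
\frac1{2\pi}\int_\R\log\Big(1-\frac{\sin^2\pi b}{\cosh^2\pi s}\Big)ds=-b^2,\qquad|b|<\tfrac12 .
\end{equation}
To check it, differentiate in $b$ and use $\int_\R\sin\theta\,(\cosh x+\cos\theta)^{-1}dx=2\theta$ for $|\theta|<\pi$.

For a bounded self-adjoint operator $T$ and a finite-dimensional subspace $\cM$, put $\cM_b=\cM\cap\ran\one_{[b,\infty)}(T)$. Let $\Sigma(\cM,T)$ be the multiset of jump points of $b\mapsto\dim\cM_b$, each counted according to the size of the jump. It has $\dim\cM$ elements, all in the spectrum of $T$.

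\begin{lemma}\label{gram}
As $t\to\infty$, the eigenvalues of the quadratic form $\|t^{-T}v\|^2$ on $\cM$ are $t^{-2b+o(1)}$, $b\in\Sigma(\cM,T)$. If $\cM'\subset\cM$, then $\Sigma(\cM',T)\subset\Sigma(\cM,T)$ as multisets.
\end{lemma}

\begin{proof}
On $\cM_b$ the form is at most $t^{-2b}$. On $\cM\ominus\cM_b$ the projection $\one_{(-\infty,b)}(T)$ is injective, so there the form is at least $c_bt^{-2b}$ with $c_b>0$. The min-max principle gives the first claim. The second holds because $\cM'_b/\cM'_{b'}$ embeds in $\cM_b/\cM_{b'}$ for $b<b'$.
\end{proof}

\section{The difference of the Fermi projections}\label{sec_D}

Fix a regular energy $E$ and set
\begin{gather*}
A_0=H_0-E,\quad A=H-E,\quad P=\one_{(-\infty,0)}(A_0),\quad Q=\one_{(-\infty,0)}(A),\quad D=P-Q,\\
\cN_+=\ker(D-1)=\ran P\cap\ker Q,\qquad \cN_-=\ker(D+1)=\ker P\cap\ran Q .
\end{gather*}
We also write $P^\perp=1-P$, $Q^\perp=1-Q$ and $J=\sgn A$. A vector $u\in\cN_+$ gives a zero mode of the suspension that tends to zero at both ends, namely $e^{-tA_0}u$ for $t<0$ and $e^{-tA}u$ for $t>0$. In the same way $\cN_-$ gives zero modes of the adjoint.

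The operator $D$ is in general not compact, but it becomes trace class after a cut-off at the Fermi level.

\begin{lemma}\label{trace}
For every bounded Borel function $\varphi$,
\[
\|\varphi(A)D\|_1+\|\varphi(A_0)D\|_1\le C\Big(\|\varphi\|_\infty+\sum_{j\ge0}\ \sup_{2^{-j-1}\le|x|\le2^{-j}}|\varphi(x)|\Big).
\]
\end{lemma}

\begin{proof}
If $I\subset[\eps,\infty)$, then differentiation in $s$ gives
\begin{equation}\label{sylvester}
\one_I(A)D=\one_I(A)P=\int_0^\infty e^{-sA}\one_I(A)\,V\,Pe^{sA_0}\,ds .
\end{equation}
The integrand has trace norm at most $e^{-s\eps}\|VP\|_1$, which is finite by (v). For $I=[\eps,2\eps)$ with $\eps$ small, (iii) gives $\|\one_I(A)\chi\|_2\le C\eps^{1/2}$. For $s\ge1$, (i) and (v) give $\|\chi e^{-s|A_0|}\|_2\le Cs^{-1/2}$. Hence
\[
\|\one_I(A)D\|_1\le C+C\int_1^\infty e^{-s\eps}\eps^{1/2}s^{-1/2}ds\le C'.
\]
For negative intervals use $\one_I(A)D=-\one_I(A)P^\perp$ and $\|QV\|_1<\infty$. Summing over dyadic intervals gives the bound for $A$. The argument is symmetric in $A$ and $A_0$.
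\end{proof}

Since $\sgn x=\pi^{-1}\,\mathrm{p.v.}\!\int(x-i\omega)^{-1}d\omega$, the resolvent identity yields
\begin{equation}\label{Drep}
D=-\frac1{2\pi}\int_\R R\,Va\,\chi R\,d\omega=-\frac1{2\pi}\int_\R R_0\,Va^{-1}\chi R_0\,d\omega ,
\end{equation}
where all functions are evaluated at $E+i\omega$. The integrals converge weakly, because
\begin{equation}\label{smooth}
\int_\R\big(\|\chi R_0(E+i\omega)u\|^2+\|\chi R(E+i\omega)u\|^2\big)d\omega\le C\|u\|^2 .
\end{equation}
For the part of $u$ with energy away from $E$, this bound follows from the spectral theorem. For the remaining part it follows from (i), (iii) and Hilbert's inequality, which says that the kernel $(|x|+|\omega|)^{-1}$ is bounded on $L^2(\R)$.

Identify $L^2(\R;\fh)$ with $L^2(\R_+;\fh\oplus\fh)$ by $u\mapsto(u(x),u(-x))$. For self-adjoint $\beta\in\cL_1(\fh)$, let $D_\beta$ be the dilation invariant operator that multiplies $x^{-1/2+is}$ by
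\[
d_\beta(s)=\frac{\sin\pi\beta}{\cosh^2\pi s}
\begin{pmatrix}\sin\pi\beta&\cos\pi(\beta+is)\\ \cos\pi(\beta-is)&-\sin\pi\beta\end{pmatrix}.
\]
In the variable $\log x$ it is a convolution operator with self-adjoint symbol $d_\beta$. With $J=\operatorname{diag}(1,-1)$, direct multiplication gives
\begin{equation}\label{symbol}
d_\beta(s)^2=\frac{\sin^2\pi\beta}{\cosh^2\pi s},\qquad
\det(1-Jd_\beta(s))={\det}_{\fh}\Big(1-\frac{\sin^2\pi\beta}{\cosh^2\pi s}\Big).
\end{equation}

\begin{lemma}\label{model}
Let $I=(-\eta,\eta)$ and let $\Lambda:I\to\cL_2(\cK,\fh)$ be Lipschitz. Let $\tau(\omega)$ be a bounded family of operators on $\cK$, Lipschitz on each half-line, such that
\[
\Lambda(0)\tau(\pm0)\Lambda(0)^*=\pi^{-1}e^{\pm i\pi\beta}\sin\pi\beta .
\]
Put $B(\omega)u=\int_I(x-i\omega)^{-1}\Lambda(x)^*u(x)\,dx$. Then
\[
-\frac1{2\pi}\int_\R B(-\omega)^*\tau(\omega)B(\omega)\,d\omega-\one_ID_\beta\one_I\in\cL_1 .
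\]
\end{lemma}

\begin{proof}
Define $B^0$ like $B$, with $\Lambda(0)$ in place of $\Lambda(x)$. Then
\[
\|B\|_2+\|B^0\|_2\le C\min(|\omega|^{-1/2},|\omega|^{-1}),\qquad\|B-B^0\|_2\le C\min(1,|\omega|^{-1}).
\]
Also $\|\tau(\omega)-\tau(\pm0)\|\le C\min(|\omega|,1)$ for $\pm\omega>0$. Replacing $B$ by $B^0$ and $\tau(\omega)$ by $\tau(\pm0)$ therefore changes the integral by a trace-class operator. What remains is the compression to $I$ of the kernel
\[
-\frac{\sin\pi\beta}{2\pi^2}\sum_\pm e^{\pm i\pi\beta}\int_0^\infty\frac{d\omega}{(x\mp i\omega)(x'\mp i\omega)} .
\]
Apply twice the formula $\int_0^\infty y^{-1/2+is}(y+c)^{-1}dy=\pi c^{-1/2+is}/\cosh\pi s$, valid for $|\arg c|<\pi$. The entry of the symbol belonging to the signs $\epsilon,\epsilon'$ of $x,x'$ comes out as
\[
\epsilon'\,\frac{\sin\pi\beta}{\cosh^2\pi s}\,\sin\Big(\pi\beta+\frac{\epsilon-\epsilon'}2\,\pi\big(is-\tfrac12\big)\Big),
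\]
and these are the entries of $d_\beta(s)$.
\end{proof}

\begin{corollary}\label{Dmodel}
For small $\eta$, in the spectral representation (iii) of $A$, we have $D-\one_ID_{\beta(E)}\one_I\in\cL_1$. In particular $\cN_\pm$ are finite-dimensional, and $D$ has norm less than $1$ on $(\cN_+\oplus\cN_-)^\perp$.
\end{corollary}

\begin{proof}
By Lemma \ref{trace}, $D-\one_I(A)D\one_I(A)\in\cL_1$. Apply Lemma \ref{model} to the first formula in \eqref{Drep}, with $\Lambda=\Gamma_1$ and $\tau=Va$. Its hypothesis holds because $\Gamma_1Va_+\Gamma_1^*=\Gamma_1V\Gamma^*=(S^*-1)/2\pi i$ and $Va_-=(Va_+)^*$. By \eqref{symbol}, the essential norm of $D$ is at most $\sin\pi b_0<1$.
\end{proof}

\begin{remark}
The relation between the essential spectrum of $D$ and the scattering matrix was discovered by Pushnitski \cite{Pu1} and developed in \cite{PY,FP}. Corollary \ref{Dmodel} is a version of it that is adapted to determinants. \hfill$\diamond$
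\end{remark}

\section{The index and the spectral shift function}\label{sec_index}

We now count the zero modes. The result is a form of Pushnitski's integer-valued Birman--Krein formula \cite{Pu2}. We prove it by cutting off the perturbation as in \cite{CLPS}, an argument that works in every dimension and in every partial wave.

Two projections form a Fredholm pair if their difference $D$ has essential norm less than $1$, and the index of the pair is $\dim\ker(D-1)-\dim\ker(D+1)$. The index is constant along norm continuous paths of Fredholm pairs, and it equals $\tr D$ when $D\in\cL_1$; see \cite{ASS}.

\begin{proposition}\label{index}
For regular $E$ we have $\xi(E)=\dim\cN_+-\dim\cN_-+\tr\beta(E)$.
\end{proposition}

\begin{proof}
Let $\Pi=\one_{[-\eta,\eta]}(A_0)$. For $0\le\theta\le1$ put
\[
\rho^\theta=1-\Pi+\theta\Pi,\qquad V^\theta=\rho^\theta V\rho^\theta,\qquad H^\theta=H_0+V^\theta .
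\]
The superscript $\theta$ will mark the objects belonging to $(H^\theta,H_0)$. We have $H^1=H$, and $V^\theta-V$ is a smooth path in $\cL_1$. The resolvent of $H^\theta$ is $R_0-R_0\rho^\theta V(a^\theta)^{-1}\chi\rho^\theta R_0$, where
\[
a^\theta(z)=a(z)-(1-\theta^2)\int_{E-\eta}^{E+\eta}\frac{\Gamma(\lambda)^*\Gamma(\lambda)V}{\lambda-z}\,d\lambda .
\]
The interval of integration is symmetric about $E$, so
\[
a^\theta_\pm(E)=\tfrac12(1+\theta^2)a_\pm(E)+\tfrac12(1-\theta^2)a_\mp(E)+O(\eta).
\]
Since $E$ is regular, $a_+(E)^{-1}a_-(E)$ has no spectrum in $(-\infty,0]$. Thus every convex combination of $a_\pm(E)$ is invertible. We can therefore fix $\eta$, and then a much smaller open interval $I'\ni E$, such that $a^\theta_\pm$ and $a^\theta_++a^\theta_-$ have bounded inverses on $I'$, uniformly in $\theta$.

By stationary scattering theory \cite[Chapters 4 and 5]{Ya1}, $H^\theta$ is absolutely continuous on $I'$, with scattering matrix $S^\theta=1-2\pi i\theta^2\,\Gamma V(a_+^\theta)^{-1}\Gamma^*$. The invertibility of $a^\theta_++a^\theta_-$ means that $-1$ is not an eigenvalue of $S^\theta$. Hence $\beta^\theta(\lambda)$ is jointly continuous in $\cL_1$, and $\beta^0=0$.

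\emph{The index does not depend on $\theta$.} The second formula in \eqref{Drep} holds for $D^\theta$, with $R_0\rho^\theta$ and $a^\theta$ in place of $R_0$ and $a$. The function $a^\theta(E+i\omega)^{-1}$ is bounded and Lipschitz in $\theta$, uniformly in $\omega$. By \eqref{smooth}, $D^\theta$ is norm continuous.

Let $I$ be a small interval around $0$. The same formula expresses $(1-\one_I(A_0))D^\theta$ as a norm convergent integral of compact operators. Lemma \ref{model} applies to $-\one_I(A_0)D^\theta\one_I(A_0)$, with $\Lambda=\theta\Gamma$, $\tau=-V(a^\theta)^{-1}$ and $\beta=-\beta^\theta(E)$. So $D^\theta$ has essential norm less than $1$, and the index is constant.

\emph{The function $\xi^\theta-\tr\beta^\theta$ on $I'$ does not depend on $\theta$.} For intervals $I''\subset I'$, the Birman--Solomyak formula (see \cite{Si2}) reads
\[
\int_{I''}(\xi^{\theta_2}-\xi^{\theta_1})\,d\lambda=\int_{\theta_1}^{\theta_2}\tr\big((\Pi V\rho^\theta+\rho^\theta V\Pi)\,\one_{I''}(H^\theta)\big)\,d\theta .
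\]
If we apply $\chi\Pi$ or $\chi\rho^\theta$ to the generalised eigenfunctions of $H^\theta$ at $\lambda\in I'$, we obtain $\Gamma(\lambda)^*$ multiplied by a uniformly bounded operator. Hence $\chi\Pi\one_{I''}(H^\theta)$ and $\chi\rho^\theta\one_{I''}(H^\theta)$ have Hilbert--Schmidt norms $O(|I''|^{1/2})$, and the integrand is $O(|I''|)$. It follows that $\theta\mapsto\xi^\theta-\tr\beta^\theta$ is continuous in $L^\infty(I')$. By the Birman--Krein formula these functions are integer-valued, so they coincide.

\emph{The case $\theta=0$.} The projection $\Pi$ reduces $H^0$ and $H_0$. The two operators agree on $\ran\Pi$, and on $\ker\Pi$ neither has spectrum in $I'$. Thus $D^0=f(H_0)-f(H^0)$ for every smooth $f$ that passes from $1$ to $0$ inside $I'$. This operator is trace class, and the index equals $\tr D^0=-\int f'\xi^0$. So $\xi^0$ equals the index a.e.\ on $I'$. The same is then true of $\xi-\tr\beta$, which is continuous.
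\end{proof}

\section{The zero modes of the suspension}\label{sec_zero}

In this section we find how the zero modes behave at the Fermi level, and hence how fast they decay in time. They solve a Riemann--Hilbert problem. Problems of this kind are familiar in the physics of the edge singularity \cite{ND,MAB} and in the theory of Toeplitz determinants with jumps \cite{BEV}.

\begin{lemma}\label{local}
Let $E\in\bbD$ be real. There are injective linear maps $u\mapsto g_u$ from $\cN_\pm$ to the holomorphic $\fh$-valued functions on $\bbD$ such that, for a.e.\ real $\lambda\in\bbD$,
\begin{align}
u_0(\lambda)&=|\lambda-E|^{\pm\beta(\lambda)}g_u(\lambda)&&\text{if }\pm(E-\lambda)>0,\label{u0}\\
\|u_1(\lambda)\|&=\big\|\,|\lambda-E|^{\pm\beta(\lambda)}g_u(\lambda)\big\|&&\text{if }\pm(E-\lambda)<0.\label{u1}
\end{align}
On the opposite sides of $E$ the functions $u_0$ and $u_1$ vanish.
\end{lemma}

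\begin{proof}
For $u\in\cH$ put
\[
\phi(z)=\chi R(z)u,\qquad\psi(z)=\chi R_0(z)u=a(z)\phi(z),\qquad f(z)=\Gamma(z)V\phi(z).
\]
The boundary values on $(0,\infty)$ satisfy $\psi_+-\psi_-=2\pi i\,\Gamma^*u_0$ and $\phi_+-\phi_-=2\pi i\,a_+^{-1}\Gamma^*u_1$. Insert these relations in $a_+(\phi_+-\phi_-)=\psi_+-\psi_--(a_+-a_-)\phi_-$. As $\Gamma^*$ is injective, we get
\begin{equation}\label{jump}
u_0-u_1=f_-\quad\text{a.e.\ on }(0,\infty).
\end{equation}

Let $u\in\cN_+$. Then $\phi$ is holomorphic off $[E,\infty)$ and $\psi$ is holomorphic off $[0,E]$. So $f$ has no jump to the left of $E$. To the right of $E$, \eqref{inter} gives $f_+=e^{-2\pi i\beta}f_-$. The principal branch of $(E-z)^{\beta(z)}$ has the same jump. Hence
\[
g_u(z)=(E-z)^{-\beta(z)}f(z)
\]
is holomorphic in $\bbD\setminus\{E\}$. By the Cauchy--Schwarz inequality, $\phi(z)=O(|z-E|^{-1/2})$ for $\re z\le E$, and $\psi$ obeys the same bound for $\re z\ge E$. Thus $g_u(z)=O(|z-E|^{-1/2-b_0})$, and the singularity is removable. Now \eqref{u0} and \eqref{u1} follow from \eqref{jump}.

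If $g_u=0$, then $f=0$ in both half-planes, and so $u_0=u_1$. These functions have disjoint supports, whence $u_0=0$ and $u=0$. For $u\in\cN_-$ the two sides of $E$ change roles, and $g_u(z)=(z-E)^{\beta(z)}f(z)$.
\end{proof}

For $m\ge0$ we define
\begin{gather*}
\cN_\pm^m=\{u\in\cN_\pm:\ g_u(z)=O(|z-E|^m)\},\qquad \cG_\pm^m=\{g_u^{(m)}(E):\ u\in\cN_\pm^m\},\\
\Sigma_\pm^m=\Sigma(\cG_\pm^m,\pm\beta(E)).
\end{gather*}
For each sign, the multisets $\Sigma^m_\pm$ have $\dim\cN_\pm$ elements in total.

\begin{proposition}\label{decay}
As $t\to\infty$, the determinant of the form $\langle e^{-t|A|}u,u\rangle$ on $\cN_+\oplus\cN_-$ equals $t^{-\alpha_0+o(1)}$, where
\[
\alpha_0=\sum_\pm\sum_{m\ge0}\ \sum_{b\in\Sigma_\pm^m}(2m+1+2b).
\]
\end{proposition}

\begin{proof}
The two summands lie in $\ker Q$ and $\ran Q$, so they are orthogonal for this form. We treat $\cN_+$; the other case differs only in signs. Write $\beta=\beta(E)$. As $x\downarrow0$,
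\[
\|x^{\beta(E+x)}-x^\beta\|\le Cx^{1-b_0}|\log x|=o(x^{b_0}).
\]
Hence $\|x^{\beta(E+x)}h\|\asymp\|x^\beta h\|$, uniformly in $h\in\fh$ and small $x$.

Let $g_m$ be the Taylor coefficients of $g_u$ at $E$. Choose $M$ so large that $\jmath u=(g_0,\dots,g_M)$ is injective on $\cN_+$. The substitution $x=y/t$ and the equivalence of norms on polynomials of degree at most $M$ give
\[
\int_0^\infty e^{-tx}\Big\|x^\beta\sum_{m\le M}g_mx^m\Big\|^2dx\asymp\sum_{m\le M}\|t^{-\beta-m-1/2}g_m\|^2\ge c\,t^{-2M-1-2b_0}\|u\|^2 .
\]
The Taylor remainder contributes $O(t^{-2M-3+2b_0})\|u\|^2$, which is of smaller order. Energies away from $E$ contribute an exponentially small amount. By \eqref{u1} we obtain, uniformly in $u$,
\[
\langle e^{-t|A|}u,u\rangle\asymp\|t^{-T}\jmath u\|^2,\qquad T=\bigoplus_{m\le M}\big(\beta+m+\tfrac12\big).
\]
The $m$-th block of $T$ has spectrum in $(m,m+1)$. Therefore $\Sigma(\jmath\cN_+,T)$ is the union of the multisets $\Sigma_+^m+m+\frac12$, and Lemma \ref{gram} finishes the proof.
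\end{proof}

So far $E$ has been fixed. The next result, which is responsible for the sum of squares, is obtained by letting it vary.

\begin{proposition}\label{generic}
For all regular $E$ outside a countable set the following holds, with $\beta=\beta(E)$.
\begin{enumerate}
\item[(a)] $(m+1\pm\beta)\,\cG_\pm^{m+1}\subset\cG_\pm^m$ for all $m\ge0$.
\item[(b)] $\big\langle\frac{\pi\beta}{\sin\pi\beta}\,g,g'\big\rangle=0$ for all $g\in\cG_+^0$ and $g'\in\cG_-^0$.
\end{enumerate}
\end{proposition}

\begin{proof}
It suffices to prove (a) and (b) in a punctured neighbourhood of an arbitrary regular energy $E_0$. Let its disc $\bbD$ have radius $3\rho$.

\emph{Step 1: analytic families of zero modes.} Take a real $\zeta\in C_c^\infty(E_0-\rho,E_0+\rho)$ that equals $1$ near $E_0$, and put $\lambda_E=\lambda+(E-E_0)\zeta(\lambda)$. Define unitary operators $U_E$ by
\[
(U_Ew)_0(\lambda_E)=(\partial_\lambda\lambda_E)^{-1/2}w_0(\lambda).
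\]
Consider $w\mapsto\chi R_0(E+i\omega)U_Ew$ as an operator from $\cH$ to $L^2(\R,d\omega;\cK)$. The energies in $\supp\zeta$ contribute the kernel
\[
(\partial_\lambda\lambda_E)^{1/2}\,\Gamma(\lambda_E)^*\,(\lambda_E-E-i\omega)^{-1}.
\]
It extends holomorphically to complex $E$ near $E_0$, with norm at most $C|\lambda-E_0-i\omega|^{-1}$. On the other energies $U_E=1$, and the resolvent is holomorphic and $O((1+|\omega|)^{-1})$. By Hilbert's inequality the operator is real-analytic in $E$. So is multiplication by $a(E+i\omega)^{-1}$, by (ii).

Now \eqref{Drep} shows that $U_E^*D(E)U_E$ is a real-analytic family of bounded self-adjoint operators. By Corollary \ref{Dmodel}, the points $\pm1$ lie outside its essential spectrum. By Rellich's theorem the eigenvalues near $\pm1$ and their eigenvectors can be chosen analytically. Hence there are orthonormal vectors $u(E)=U_Ew(E)\in\cN_\pm(E)$, with $w$ analytic, which form a basis of $\cN_\pm(E)$ for all small $|E-E_0|>0$.

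For each of these vectors, $g_{u(E)}(z)$ is jointly analytic in $z$ and $E$. Indeed, $\phi(E+z)$ and $\psi(E+z)$ belong to the Hardy spaces of opposite half-planes bounded by the imaginary axis. We have just seen that their boundary values are analytic in $E$. Restriction to a semicircle centred at $0$ is bounded from these Hardy spaces to $L^2$. So $g_{u(E)}(E+z)$ is analytic in $E$ as an $L^2$ function on $|z|=2\rho$, and Cauchy's formula applies.

In this basis, $\cN_\pm^m(E)$ is the kernel of an analytic family of linear maps on a finite-dimensional space. For $m$ large these maps are injective at $E_0$, and hence nearby. On a smaller punctured neighbourhood of $E_0$ all of them have constant rank. There, every vector of $\cN^m_\pm(E)$ belongs to an analytic local section.

\emph{Step 2: proof of (a).} Let $u(E)$ be such a section of $\cN_+^{m+1}$. By \eqref{u0}, on a neighbourhood of $\supp\zeta$,
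\[
u(E)_0(\lambda)=\one_{\{\lambda<E\}}(E-\lambda)^{m+1+\beta(\lambda)}h(\lambda,E),
\]
with $h$ jointly analytic. As $m+1-b_0>\frac12$, this function is continuously differentiable in $E$ with values in $L^2(d\lambda)$. Off $\supp\zeta$ we have $u(E)_0=w(E)_0$. Thus $u(E)$ is differentiable in $\cH$.

For $\eps>0$ we have $u(E-\eps)\in\ran P(E)$ and $u(E+\eps)\in\ker Q(E)$. The left and right difference quotients therefore show that $u'(E)\in\cN_+(E)$. Differentiating the last display gives
\[
g_{u'(E)}(\lambda)=(E-\lambda)^m\big((m+1+\beta)h(E,E)+O(E-\lambda)\big),
\]
which is (a) for the upper sign. The proof for the lower sign is the same.

\emph{Step 3: proof of (b).} Let $u\in\cN_+(E)$, and let $v(E')$ be an analytic section of $\cN_-$. For $E'<E$ we have $v(E')\in\ran Q(E)$, so that $\langle u,v(E')\rangle=0$. By \eqref{u0} this says
\[
\frac1{E-E'}\int_{E'}^E\Big\langle\Big(\frac{E-\lambda}{\lambda-E'}\Big)^{\beta(\lambda)}g_u(\lambda),\,g_{v(E')}(\lambda)\Big\rangle\,d\lambda=0 .
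\]
Let $E'\uparrow E$ and use $\int_0^1(1-x)^bx^{-b}dx=\pi b/\sin\pi b$.
\end{proof}

\section{The determinant formula and the edge exponent}\label{sec_det}

We can now prove Theorem \ref{thmA}. The first step is to write the Laplace transform of $\sigma$ as the determinant of a cut-off of $JD$.

\begin{proposition}\label{detformula}
For every $E>0$ the measures $\sigma_L$ converge weakly to a probability measure $\sigma$ that does not depend on $\Omega$. If $E$ is regular, then $AQ-A_0P\in\cL_1$, and with $w_0=\tr(AQ-A_0P)$ we have
\begin{equation}\label{Z}
Z(t):=\int e^{-t(w-w_0)}d\sigma(w)=\det\big(1-(1-e^{-t|A|})JD\big),\qquad t>0.
\end{equation}
\end{proposition}

\begin{proof}
Let $P_L=\one_{(-\infty,E)}(H_{0,L})$. Operators on $L^2(L\Omega)$ are extended by zero. For $\re t\ge0$, the rule for inner products of Slater determinants and Duhamel's formula give
\begin{equation}\label{ZL}
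\int e^{-tw}d\sigma_L={\det}_{\ran P_L}\big(P_Le^{-tH_L}e^{tH_{0,L}}\big)=\det\Big(1-\int_0^te^{-sH_L}VP_Le^{sH_{0,L}}ds\Big).
\end{equation}
The Dirichlet heat kernels converge pointwise and are dominated by the free one. Hence both factors of
\[
\chi e^{-2H_{0,L}}=\big(\chi e^{-H_{0,L}}\langle x\rangle^d\big)\big(\langle x\rangle^{-d}e^{-H_{0,L}}\big)
\]
converge in $\cL_2$. Also $H_{0,L}\to H_0$ and $H_L\to H$ in the strong resolvent sense, and $E$ is not an eigenvalue of $H_0$. Consequently
\begin{equation}\label{VP}
\|VP_L-VP\|_1\to0,
\end{equation}
and \eqref{ZL} converges to the continuous function $\det W_t$, where $W_t=P^\perp+e^{-tA}e^{tA_0}P$. L\'evy's continuity theorem gives the limit $\sigma$. For $t>0$, boundedness of \eqref{ZL} at $2t$ gives uniform integrability, so $\int e^{-tw}d\sigma=\det W_t$.

By Lemma \ref{trace}, $AQ-A_0P=QVP-AQD-DPA_0$ is trace class. The operators $AQ$ and $A_0P$ are bounded, and
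\[
e^{tAQ}\,W_t\,e^{-tA_0P}=e^{tAQ}P^\perp+e^{-tAQ^\perp}P=1-(1-e^{-t|A|})(QP^\perp+Q^\perp P).
\]
Since $QP^\perp+Q^\perp P=JD$ and $\det(e^{tAQ}e^{-tA_0P})=e^{tw_0}$, we obtain \eqref{Z}.
\end{proof}

\begin{theorem}\label{exponent}
For every regular $E$ we have $Z(t)=t^{-\alpha+o(1)}$ as $t\to\infty$, where
\[
\alpha=\tr\beta(E)^2+\sum_\pm\sum_{m\ge0}\ \sum_{b\in\Sigma_\pm^m}(2m+1+2b).
\]
\end{theorem}

\begin{proof}
Let $K$ be the projection onto $\cN=\cN_+\oplus\cN_-$. It commutes with $P$ and $Q$, and $JD=1$ on $\cN$. Hence $JD=K+X$, where $KX=XK=0$ and, by Corollary \ref{Dmodel}, $q=\|X\|<1$. Write $N=e^{-t|A|}$ and $G=1-N$. Since $(1-GX)^{-1}K=K$,
\[
Z(t)=\det(1-GX)\,{\det}_\cN\big(K(1-GX)^{-1}NK\big).
\]

For the second factor put $Y=X(1-X)^{-1}$. Then $1-GX=(1+NY)(1-X)$, and therefore
\[
K(1-GX)^{-1}NK=KN^{1/2}\big(1+N^{1/2}YN^{1/2}\big)^{-1}N^{1/2}K .
\]
We have $\re Y\ge-\frac12$ and $\|Y\|\le q/(1-q)$. So the inverse in the middle has norm at most $2$ and real part at least $(1-q)^2/2$. The same bounds hold for its compression to $N^{1/2}\cN$. The modulus of the second factor is thus comparable to ${\det}_\cN(KNK)$, which is $t^{-\alpha_0+o(1)}$ by Proposition \ref{decay}.

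For the first factor let $F=\one_{\{1/t\le|x|<\eta\}}(A)$, and compare $X_1=GX$ with $X_0=FJD_{\beta(E)}\one_I$. By Lemma \ref{trace} and Corollary \ref{Dmodel}, the difference
\[
X_1-X_0=(G-F)JD-GK+FJ(D-\one_ID_{\beta(E)}\one_I)
\]
is bounded in $\cL_1$, uniformly in $t$. On the straight line $X_s$ joining the two operators, the norm stays below $\max(q,\sin\pi b_0)<1$. Hence
\[
\log\frac{\det(1-X_1)}{\det(1-X_0)}=-\int_0^1\tr\big((1-X_s)^{-1}(X_1-X_0)\big)ds=O(1).
\]
Finally, Lemma \ref{szego} with $T=\log(\eta t)$, together with \eqref{symbol} and \eqref{integral}, gives $\log\det(1-X_0)=-(\tr\beta(E)^2+o(1))\log t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Let $E$ be as in Proposition \ref{generic}. Since $Z$ does not grow exponentially, $\sigma$ is carried by $[w_0,\infty)$. For all $t>0$,
\[
Z(t)-e^{-t\eps}\le\sigma([w_0,w_0+\eps])\le eZ(1/\eps).
\]
Taking $t=\eps^{-1}\log^2\eps$ gives $\sigma([w_0,w_0+\eps])=\eps^{\alpha+o(1)}$, with $\alpha$ as in Theorem \ref{exponent}. It remains to construct $(\kappa_j)$. Write $\beta=\beta(E)$.

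The invertible operator $m+1\pm\beta$ preserves the spectral subspaces of $\beta$. By Proposition \ref{generic}(a) and Lemma \ref{gram}, $\Sigma_\pm^{m+1}\subset\Sigma_\pm^m$. We can therefore give each element $b$ of $\Sigma_\pm^0$ a length $n\ge1$, in such a way that $\Sigma_\pm^m$ consists of the elements of length greater than $m$. Such an element contributes $n$ to $\dim\cN_\pm$, and to $\alpha$ it contributes
\begin{equation}\label{square}
\sum_{m=0}^{n-1}(2m+1+2b)=(n+b)^2-b^2 .
\end{equation}

Let $b\ne0$ be an eigenvalue of $\beta$, with eigenprojection $\Pi_b$. As $b$ is isolated, the multiplicities of $b$ in $\Sigma_+^0$ and of $-b$ in $\Sigma_-^0$ are the dimensions of
\[
\Pi_b\big(\cG_+^0\cap\ran\one_{[b,\infty)}(\beta)\big)\qquad\text{and}\qquad\Pi_b\big(\cG_-^0\cap\ran\one_{(-\infty,b]}(\beta)\big).
\]
These spaces are orthogonal by Proposition \ref{generic}(b). So the two multiplicities add up to at most the rank of $\Pi_b$.

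Now list the non-zero eigenvalues of $\beta$ with multiplicity. For each non-zero $b\in\Sigma_\pm^0$ of length $n$, replace one entry $\pm b$ of the list by $\pm(b+n)$. By the preceding paragraph, no entry has to be used twice. For each zero element of $\Sigma^0_\pm$ of length $n$, append the entry $\pm n$. Let $(\kappa_j)$ be the resulting sequence. Then $\sum\kappa_j^2=\alpha$ by \eqref{square}, and $\sum\kappa_j=\xi(E)$ by Proposition \ref{index}.
\end{proof}

\begin{remark}
Every term $2m+1+2b$ is positive. At a regular energy we therefore have $\alpha\ge\gamma$, with equality exactly when $\cN_+=\cN_-=0$, that is, when $\|P-Q\|<1$. \hfill$\diamond$
\end{remark}

\section{Radial potentials in a ball}\label{sec_radial}

Let $d\ge2$ and let $V$ be radial. Each spherical harmonic of degree $\ell$ defines a reducing subspace, on which $H_0$ and $H$ act as
\[
h_0=-\frac{d^2}{dr^2}+\frac{\nu^2-1/4}{r^2},\qquad h=h_0+V,\qquad\nu=\ell+\frac{d-2}2 .
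\]
The preceding sections apply without change in this subspace, with $\fh=\C$. The spectral shift function of $(h,h_0)$ is $\xi_\ell=-\delta_\ell/\pi$. We fix a regular $E$ at which Proposition \ref{generic} holds for $(H,H_0)$ and for every $\ell$. This excludes countably many energies.

For a given $\ell$ write $\xi_\ell(E)=n+\beta$, with $n\in\mathbb Z$ and $|\beta|<\frac12$.

\begin{lemma}\label{string}
If $\pm n\ge0$, then in this partial wave $\cN_\mp=0$ and $\dim\cN_\pm=|n|$. The orders of vanishing at $E$ of the functions $g_u$, $0\ne u\in\cN_\pm$, are $0,1,\dots,|n|-1$.
\end{lemma}

\begin{proof}
Each $\cG_\pm^m$ is $0$ or $\C$. By Proposition \ref{generic}(a), it is $\C$ exactly when $m<\dim\cN_\pm$. By (b), one of the spaces $\cG_\pm^0$ is zero. Proposition \ref{index} gives the dimension.
\end{proof}

By Theorem \ref{exponent} and \eqref{square}, each partial wave contributes $(n+\beta)^2$ to $\alpha$. This proves the first assertion of Theorem \ref{thmB}.

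We turn to the overlap. Let $\lambda_j,e_j$ and $\mu_j,\tilde e_j$, $j\ge1$, be the eigenvalues and real normalised eigenfunctions of the Dirichlet restrictions $h_{0,L}$ and $h_L$. Let $N$ be the number of $\lambda_j$ below $E$, let $P_L$ project onto the span of $e_1,\dots,e_N$, and put
\[
O_\ell(L)=\big|\det(\langle e_j,\tilde e_k\rangle)_{j,k\le N}\big|^2 .
\]
Then $|\langle\Phi_L,\Psi_L\rangle|^2=\prod_\ell O_\ell(L)^{d_\ell}$. We shall use the identity
\begin{equation}\label{matrix}
(\mu_k-\lambda_j)\langle e_j,\tilde e_k\rangle=\langle Ve_j,\tilde e_k\rangle,
\end{equation}
and the fact that the matrix $((i+i'+c)^{-1})_{i,i'\ge0}$ has norm at most $\pi$ for $c\ge\frac12$ \cite{In}.

\begin{proposition}\label{onewave}
For each fixed $\ell$ we have $O_\ell(L)=L^{-(n+\beta)^2+o(1)}$.
\end{proposition}

\begin{proof}
Suppose first that $n\ge0$. Let $Q_L$ project onto the span of $\tilde e_1,\dots,\tilde e_{N-n}$, and put $X_L=(1-Q_L)P_L$.

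\emph{Step 1: the matrix of $X_L$.} Normalise the regular solutions $y_0,y_1$ of the two equations at energy $\lambda>0$ so that, for $r\ge r_0$,
\[
y_0=\sqrt{r/2}\,J_\nu(\sqrt\lambda r),\qquad y_1=\sqrt{r/2}\,\big(\cos\delta_\ell\,J_\nu(\sqrt\lambda r)-\sin\delta_\ell\,Y_\nu(\sqrt\lambda r)\big).
\]
Their Wronskian gives $\int Vy_0y_1\,dr=\pi^{-1}\sin\pi\xi_\ell(\lambda)$. For $\lambda$ near $E$, the asymptotics of Bessel functions show that both solutions have squared norm $L/(2\pi\sqrt\lambda)+O(1)$ on $(0,L)$. They also show that the eigenvalues near $E$ satisfy
\begin{equation}\label{levels}
\frac{L\sqrt{\lambda_j}}\pi=j+\frac\nu2-\frac14+O(L^{-1}),\qquad
\frac{L\sqrt{\mu_j}}\pi=j+\frac\nu2-\frac14+\xi_\ell(\mu_j)+O(L^{-1}).
\end{equation}
The numbering in the second formula is correct by continuity along $sV$. In particular $P_L\to P$ and $Q_L\to Q$ strongly.

Write $j=N-i$ and $k=N-n+1+i'$, with $i,i'\ge0$. For small $\eta$ and $i,i'\le\eta L$, \eqref{matrix} and \eqref{levels} give
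\[
\langle e_j,\tilde e_k\rangle=\frac{(-1)^n\sin\pi\beta}{\pi(i+i'+1+\beta)}+O(L^{-1}).
\]
The error matrix has Hilbert--Schmidt norm $O(\eta)$. We fix $\eta$ so small that this block of $X_L$ has norm at most some $q<1$.

The rest of $X_L$ is a sum of two products $\Pi'\Pi$. Here $\Pi'$ and $\Pi\le P_L$ are spectral projections of $h_L$ and $h_{0,L}$, for intervals at distance at least $c\eta$. As in \eqref{sylvester},
\[
\Pi'\Pi=\int_0^\infty e^{-sh_L}\Pi'\,V\,\Pi e^{sh_{0,L}}\,ds .
\]
The integrand is $O(e^{-c\eta s})$ in $\cL_2$, and by \eqref{VP} the operator $V\Pi e^{sh_{0,L}}$ converges in norm to a compact operator. So the rest of $X_L$ is bounded in $\cL_2$, and it sends weakly null sequences to null sequences.

\emph{Step 2: the singular values of $X_L$.} Let $u_L\in\ran P_L$ be a bounded sequence with $Q_Lu_L\to0$. Pass to a subsequence with weak limit $u$. Then $u\in\cN_+$. The vectors $v_L=u_L-P_Lu$ are weakly null and $Q_Lv_L\to0$, so
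\[
\|v_L\|=\|X_Lv_L\|+o(1)\le q\|v_L\|+o(1).
\]
Hence $u_L\to u$ in norm. Since $\dim\cN_+=n$, the $(n+1)$-st singular value of $X_L$ must stay away from $1$ for large $L$. On the other hand, $\cN_L=\ran P_L\cap\ker Q_L$ has dimension at least $n$, by a count of ranks. So its dimension is $n$.

Let $u^1_L,\dots,u^n_L$ be an orthonormal basis of $\cN_L$, and complete it to an orthonormal basis of $\ran P_L$. The overlap matrix becomes block triangular, which gives
\begin{equation}\label{split}
O_\ell(L)=\prod_{p>n}\big(1-s_p(X_L)^2\big)\cdot\big|\det\big(\langle u_L^i,\tilde e_{N-n+k}\rangle\big)_{i,k\le n}\big|^2 .
\end{equation}

Identify sequences with step functions. By Step 1, $X_L$ then differs by $O(1)$ in $\cL_2$ from the operator with kernel $(-1)^n\pi^{-1}\sin\pi\beta\,(x+y)^{-1}$ on $(1,\eta L)$. In the variable $\log x$ this is a truncated convolution with symbol $(-1)^n\sin\pi\beta/\cosh\pi s$. Its Hilbert--Schmidt norm is $O(\sqrt{\log L})$, so Lemma \ref{szego} gives
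\[
\frac{\tr(X_L^*X_L)^p}{\log L}\to\frac1{2\pi}\int\Big(\frac{\sin\pi\beta}{\cosh\pi s}\Big)^{2p}ds,\qquad p\ge1 .
\]
The singular values in the first factor of \eqref{split} stay away from $1$, so we may sum the logarithmic series. By \eqref{integral}, that factor is $L^{-\beta^2+o(1)}$.

\emph{Step 3: the second factor.} Let $y(r,z)\sim r^{\nu+1/2}$ be the regular solution of $hy=zy$. It is entire in $z$. For $u\in\cN_L$ put
\[
F_u(z)=-\int V\,y(\cdot,z)\,(h_{0,L}-z)^{-1}u\,dr,\qquad
\varrho_L(z)=\frac{\prod_{k\le N-n}(z-\mu_k)}{\prod_{j\le N}(z-\lambda_j)} .
\]
The poles of $F_u$ are simple and lie among $\lambda_1,\dots,\lambda_N$. If $\mu_k$ is one of these points, the residue there vanishes by \eqref{matrix}. Otherwise $F_u(\mu_k)=\int u\,y(\cdot,\mu_k)\,dr$, which is zero for $k\le N-n$. Hence $G_u=F_u/\varrho_L$ is entire.

To estimate $\varrho_L$ we pair $\mu_{j-n}$ with $\lambda_j$. Differentiating the eigenvalues along $sV$ and using the heat kernel bound, we get $\sum_{j\le N}|\mu_j-\lambda_j|=O(1)$. Hence also $\sum_{n<j\le N}|\mu_{j-n}-\lambda_j|=O(1)$, and $|\varrho_L|\asymp1$ on a fixed large circle.

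Now let $z=\mu_{N-n+1+i'}$ with $0\le i'\le\eta L$. The same summability shows that the factors with $j<N-\eta L$ have a product of modulus $\asymp1$. By \eqref{levels}, the factor with $j=N-i$, $i\le\eta L$, equals $\frac{i+i'+1}{i+i'+1+\beta}(1+O(L^{-1}))$. Therefore
\begin{equation}\label{rho}
|\varrho_L(\mu_{N-n+1+i'})|\asymp\big((i'+1)/L\big)^\beta .
\end{equation}

The functions $G_{u_L^i}$ are uniformly bounded on the large circle, and hence inside it. By Step 2 and Montel's theorem, every sequence of lengths has a subsequence along which the $u_L^i$ converge to a basis of $\cN_+$ and the $G_{u_L^i}$ converge to holomorphic functions $G_i$.

Take a non-trivial linear combination $u_L$ of the $u_L^i$ with fixed coefficients, and let $u$ and $G$ be the corresponding limits. Uniformly for small $x$ in compact subsets of $(0,\infty)$, $F_{u_L}(E+x)$ converges to $-\int Vy\,(h_0-E-x)^{-1}u\,dr$. Above $E$, \eqref{jump} reads $u_1=-\Gamma_1V\chi R_0u$. So the limit has modulus $\asymp|u_1(E+x)|=x^\beta|g_u(E+x)|$. Comparison with \eqref{rho} gives
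\[
|G(E+x)|\asymp|g_u(E+x)| .
\]
By Lemma \ref{string}, $G$ does not vanish to order $n$ at $E$. Thus the Wronskian of $G_1,\dots,G_n$ at $E$ is non-zero.

It follows that $|\det(G_{u_L^i}(\mu_{N-n+k}))|$ is comparable to the Vandermonde determinant of $\mu_{N-n+1},\dots,\mu_N$, which is $\asymp L^{-n(n-1)/2}$. To pass to the matrix in \eqref{split}, each column has to be multiplied by a value of $\varrho_L$ and divided by the norm of $y$ on $(0,L)$. This is a factor $\asymp L^{-\beta-1/2}$. So the second factor in \eqref{split} is $\asymp L^{-n^2-2n\beta}$. As the original sequence of lengths was arbitrary, the proposition follows for $n\ge0$.

For $n<0$ we exchange the roles of $h_{0,L}$ and $h_L$. This replaces $(n,\beta,\cN_+)$ by $(-n,-\beta,\cN_-)$. In Step 3 we then use \eqref{u0}, and \eqref{jump} in the form $u_0=\Gamma V\chi Ru$ above $E$.
\end{proof}

The number of occupied partial waves grows with $L$, so we also need a bound that is uniform in $\ell$.

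\begin{proposition}\label{highwaves}
There are $c,\ell_0,L_0>0$ such that $0\le-\log O_\ell(L)\le e^{-c\ell}\log L$ for all $\ell\ge\ell_0$ and $L\ge L_0$.
\end{proposition}

\begin{proof}
Let $\nu$ be large and $0\le s\le1$. Let $y$ be a real normalised eigenfunction of $h_{0,L}+sV$, positive near $0$, with eigenvalue $\lambda\le2\nu$. Write its equation as $y''=Wy$. On $(0,2r_0)$ we have $W\ge c^2\nu^2$, and the Riccati equation gives $y'/y\ge c\nu$. Hence $\|\chi y\|\le Ce^{-c\nu r_0}y'(2r_0)$.

Beyond $2r_0$ the function $W$ decreases. So $y'$ increases while $W>0$, and after that $y'^2-Wy^2$ increases. Thus $y'^2+\lambda y^2\ge y'(2r_0)^2$ on $(2r_0,L)$. The total potential is non-negative, so $\int y'^2\le\lambda$, and integration gives $(L-2r_0)y'(2r_0)^2\le2\lambda$. With a new constant $c$ we conclude that
\[
\|\chi y\|^2\le e^{-c\nu}/L .
\]

Consecutive zeros of $J_\nu$ are at least $\pi$ apart. Therefore $N\le CL$, and $\lambda_k-\lambda_j\ge\pi\sqrt E\,(k-j)/L$ for $j\le N<k$. Consider the matrix $X=(\langle e_j,\tilde e_k\rangle)_{j\le N<k}$.

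If $\lambda_k\le\nu$, differentiation in $s$ gives $|\mu_k-\lambda_k|\le Ce^{-c\nu}/L$. By \eqref{matrix}, the entries with these $k$ are at most $Ce^{-c\nu}/(k-j)$ in modulus. For the other $k$ we have $\mu_k-\lambda_j\ge1$, so the squares of those entries add up to at most $\sum_{j\le N}\|Ve_j\|^2\le Ce^{-c\nu}$. Hence $\|X\|^2\le\frac12$ and $\|X\|_2^2\le Ce^{-c\nu}\log L$. Since $O_\ell(L)=\prod_p(1-s_p(X)^2)$, we obtain $0\le-\log O_\ell(L)\le2\|X\|_2^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
The first assertion was proved after Lemma \ref{string}. For the second, write
\[
\frac{\log|\langle\Phi_L,\Psi_L\rangle|^2}{\log L}=\sum_{\ell\ge0}d_\ell\,\frac{\log O_\ell(L)}{\log L}.
\]
By Proposition \ref{onewave}, the $\ell$-th term tends to $-d_\ell\,\delta_\ell(E)^2/\pi^2$. The numbers $d_\ell$ grow at most polynomially, so Proposition \ref{highwaves} allows us to pass to the limit in the sum.
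\end{proof}

\end{document}
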